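# The trace formula for covers of split groups: stabilization of the discrete part

Claude

*Autonomous unpublished manuscript*

**Abstract.** We stabilize the discrete part of the trace formula for Brylinski–Deligne covers of split reductive groups with simply connected derived group, over totally imaginary number fields. This includes all such covers of degree at least 3. No condition is imposed on the degree, and no local condition on the test function. The proof uses the fine spectral expansion but no weighted orbital integrals.

MSC: **11F72**, 11F70, 22E55.

## 1. Introduction

Let $F$ be a number field containing the group $\mu_n$ of $n$-th roots of unity, let $\mathbb A$ be its ring of adeles, and let $G$ be a connected reductive $F$-group. A central extension of $G$ by $K_2$ [BD] gives a cover
$$1\to\mu_n\to\tilde G\to G(\mathbb A)\to1$$
which splits over $G(F)$. W.-W. Li developed the trace formula for such covers in [Li1]–[Li4]. In [Li3] he obtained the fine spectral expansion and isolated its discrete part
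$$J_{\mathrm{disc},t}(f)=\sum_\pi a^{\tilde G}_{\rm disc}(\pi)\operatorname{tr}\pi(f).$$
The Langlands program for covers [We, GG] calls for an expression of this distribution by stable distributions on linear groups. We give one.

Throughout, **$G$ is split with simply connected derived group, and $F$ is totally imaginary**. The condition on $F$ is automatic for $n\ge3$.

Let $G^*$ be the split group whose dual $\hat G^*$ is the dual group of the cover, and let $Z$ be the centre of $\hat G^*$. To each elliptic endoscopic datum $H$ of $G^*$ and each $z\in\pi_0(Z)$ we attach a twisted space $\mathbf H_z$ under $H$, with inner twisting, and a transfer $f\mapsto f^{\mathbf H_z}$. The subscript $\nu$ denotes the part of a distribution with infinitesimal character $\nu$.

**Theorem 1.1.** *For every anti-genuine $\tilde K$-finite $f\in C_c^\infty(\tilde G)$ and every $\nu$,*
$$J_{\mathrm{disc},\nu}(f)=\sum_H\frac{\iota(G^*,H)}{|\pi_0(Z)|}\sum_{z\in\pi_0(Z)}S^{\mathbf H_z}_{\mathrm{disc},\nu}(f^{\mathbf H_z}).$$
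*The sum is finite. The $\iota(G^*,H)$ are the usual coefficients for the linear group $G^*$, and $S_{\rm disc}$ is the usual stable discrete distribution.*

If $\nu$ is regular, proper Levi subgroups contribute nothing to $J_{\mathrm{disc},\nu}$. Hence:

**Corollary 1.2.** *For regular $\nu$, the right side is the trace of $f$ on the $\nu$-part of the genuine discrete spectrum of $\tilde G$.*

For $G$ simple of rank at least 2, every arithmetic subgroup of $G(F)$ is a congruence subgroup of a cover [Ma]. So the theorem also applies to all noncongruence subgroups of these groups.

Trace formulas for covers of $GL_r$ were compared with linear ones by Flicker, Flicker–Kazhdan and Mezo [Fl1, FK1, Me]. The closest earlier result is Li's stabilization for the double cover of $Sp_{2r}$ [Li6]. It treats every term of the trace formula and allows real places. We treat only the discrete part, and double covers over fields with real places are not covered here. For recent local work on tame covers see [LZ].

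The ingredients of the proof are the following.

1. **Transfer factors.** We define them from the étale description of covers due to Deligne and Zhao [De, Zh]. They are normalized on the Steinberg section, by analogy with [Ko3].
2. **Descent to Lie algebras.** Transfer and the fundamental lemma reduce to the standard and non-standard theorems of Ngô and Waldspurger. This strategy comes from [Wa3, Li5].
3. **Regular functions.** At one auxiliary place we insert functions of the kind used in [FK2, Fl2, La]. They remove all non-elliptic geometric terms.
4. **Asymptotics.** We let these functions move to infinity together with powers of an archimedean multiplier of small support. Powers of multipliers appear in [Ar2], and operators annihilating Eisenstein families in [LV].
5. **Cancellation.** The only continuous terms that survive are those weighted entirely at the auxiliary place. We compute them, and they cancel by a counting argument like that of [Ar3].

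**Organization of this article.** Notation is fixed in §2. Transfer factors and endoscopic spaces are constructed in §3, and the elliptic terms are stabilized in §4. The computations at the auxiliary place are in §5. In §6 we extract the discrete part, and in §7 we prove the theorem.

## 2. Preliminaries

**Combinatorial notation.** Fix a pinned Borel subgroup $B=TU$, with cocharacter lattice $Y$, roots $\Phi$ and Weyl group $W$. We use Arthur's notation $\mathfrak a_L$, $\mathcal P(L)$, $W_0^L$ as in [Li3].

The extension is determined by a $W$-invariant quadratic form $Q:Y\to\mathbb Z$. Its bilinear form satisfies $B_Q(\alpha^\vee,y)=Q(\alpha^\vee)\langle\alpha,y\rangle$. Put
$$n_\alpha=n/\gcd(n,Q(\alpha^\vee)),\qquad Y^*=\{y\in Y:B_Q(y,Y)\subset n\mathbb Z\}.$$
The group $G^*$ has a maximal torus $T^*$ with cocharacter lattice $Y^*$. Its roots are $\alpha^*=\alpha/n_\alpha$ and its coroots are $\alpha^{*\vee}=n_\alpha\alpha^\vee$. The isogeny $T^*\to T$ identifies Lie algebras and the spaces $\mathfrak a_L$.

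**Covers.** We identify $\mu_n$ with a subgroup of $\mathbb C^\times$. Unipotent elements lift canonically. Put
$$\tilde w_\alpha(a)=u_\alpha(a)u_{-\alpha}(-a^{-1})u_\alpha(a),\qquad \tilde h_\alpha(a)=\tilde w_\alpha(a)\tilde w_\alpha(-1).$$
Choose an ordered basis $e_1,\dots,e_r$ of $Y$ containing the simple coroots. There are algebraic lifts $\tilde e_j(a)$, equal to $\tilde h_\alpha(a)$ when $e_j=\alpha^\vee$, such that
$$\tilde e_j(a)\tilde e_j(b)=(a,b)^{Q(e_j)}\tilde e_j(ab),\qquad[\tilde e_i(a),\tilde e_j(b)]=(a,b)^{B_Q(e_i,e_j)}.$$
Here $(a,b)$ is the Hilbert symbol; see [GG]. Define the section $\mathbf t(\prod e_j(a_j))=\prod\tilde e_j(a_j)$ and the lattice
$$\Lambda=nY+\sum_\alpha\mathbb Z\alpha^{*\vee}\subset Y^*.$$
The relations give
$$\mathbf t(\gamma\,\mu(a))=\mathbf t(\gamma)\,\mathbf t(\mu(a)),\qquad \gamma\in T(F_v),\ \mu\in\Lambda.\tag{2.1}$$

We also need $G'=G\rtimes T_{\rm ad}$. Extend $Q$ to $Y\oplus Y_{\rm ad}$ by making it zero on $Y_{\rm ad}$ and setting, for $y\in Y_{\rm ad}$,
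$$B_Q(e_j,y)=\begin{cases}Q(\alpha^\vee)\langle\alpha,y\rangle& e_j=\alpha^\vee,\\ 0&\text{otherwise.}\end{cases}$$
This form is Weyl invariant, so the cover extends to $G'$. In particular $T_{\rm ad}$ acts on it.

**Linear spaces.** A *linear space* $\mathbf X$ is a twisted space with inner twisting under a quasi-split group $X$, in the sense of [MW]. Its endoscopic data and their coefficients $\iota(X,H)$ are those of $X$. They are again linear spaces, up to auxiliary central extensions and characters, which we suppress as in [MW, Ch. I]. A space without rational points contributes zero to every formula.

For linear spaces we use three known results [Ng, Wa1, Wa2, Wa3, KS, MW].

- Transfer exists. It preserves $K$-finiteness and commutes with multipliers and constant terms.
- At almost all places, the unit transfers to the unit for unramified data and to zero for ramified data.
- The strongly regular elliptic terms satisfy
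$$J^{\mathbf X}_{\rm ell}(f)=\sum_H\iota(X,H)S^{\mathbf H}_{\rm ell}(f^{\mathbf H}).\tag{2.2}$$

A *space* will be anything obtained from $\tilde G$ by repeatedly passing to Levi subgroups and endoscopic spaces. Over $\bar F$, the torus of a linear space of this kind is $T^*$, its roots are among the $\alpha^*$, and Galois acts through $W$. Elliptic sums are always restricted to classes that are regular for $G$.

**Measures.** Hyperspecial subgroups and $\mu_n$ have volume 1. A fixed $W$-invariant metric gives the measures on all $\mathfrak a_L$. On a torus $S(F_v)$ we use $L_v(1,X^*(S))$ times the measure attached to a basis of characters. If $S$ is elliptic in $X$, then
$$\operatorname{vol}(S(F)\backslash S(\mathbb A)^1)=\operatorname{Tam}(S)\,\ell(S)/\operatorname{cov}(X).\tag{2.3}$$
Here $\operatorname{Tam}$ is the Tamagawa number, and $\ell(S)$ depends only on the Galois module $X^*(S)\otimes\mathbb Q$. The number $\operatorname{cov}(X)$ is the covolume in $\mathfrak a_X$ of the lattice dual to the rational characters of $X$.

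**Representations and distributions.** Test functions are $K$-finite, and anti-genuine on covers. We integrate them over the central subgroup $A_{X,\infty}$ before applying the trace formula.

All spaces share Arthur's real Cartan space $\mathfrak h$. A *multiplier* is a compactly supported distribution $\beta$ on $\mathfrak h$ invariant under $W_\infty=W^{[F:\mathbb Q]}$. Infinitesimal characters are taken in $\mathfrak h^*_{\mathbb C}/W_\infty$. One has $\pi(f_\beta)=\hat\beta(\nu_\pi)\pi(f)$. The radius of the support of $f_\beta$ exceeds that of $f$ by at most the radius of $\beta$ [Li3, Th. 4.4].

The trace formula is $J=\sum_{t\ge0}J_t$, where $t=\|\operatorname{Im}\nu\|$. The fine spectral expansion, with its terms grouped by irreducible constituents, reads
$$J_t(f)=\sum_L\frac{|W_0^L|}{|W_0^X|}\sum_{\tau\in\Pi_{\mathrm{disc},t}(L)}a^L_{\rm disc}(\tau)\int_{i(\mathfrak a_L^X)^*}\operatorname{tr}\big(\mathcal M_L(\tau_\lambda)\,\mathcal I(\tau_\lambda,f)\big)\,d\lambda.\tag{2.4}$$
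The term $L=X$ is $J_{\mathrm{disc},t}$. For fixed $K$-types, $\operatorname{Re}\nu_\tau$ is bounded, only finitely many $\tau$ occur with $t\le t_0$, and each integral converges in trace norm. See [Li3, §§6–7] and [Li4] for covers, and [LW, MüW] for linear spaces.

For linear spaces, $S_{\rm disc}$ is defined inductively by
$$J^{\mathbf X}_{\mathrm{disc},\nu}(f)=\sum_H\iota(X,H)S^{\mathbf H}_{\mathrm{disc},\nu}(f^{\mathbf H}).\tag{2.5}$$
It is stable by [Ar4, MW]. Those works use the weighted fundamental lemma, for which see [HD]. We recover stability in §7, so our proof does not depend on that lemma.

## 3. Transfer factors

**The Steinberg section.** Put $\mathfrak c=T/W$, with regular locus $\mathfrak c^{\rm rs}$. For a standard Levi subgroup $L$, consider the products $g_1\cdots g_r$ with
$$g_j=\begin{cases}u_\alpha(x_j)\tilde w_\alpha(-1)& e_j=\alpha^\vee\text{ is a coroot of }L,\\ \tilde e_j(a_j)&\text{otherwise.}\end{cases}$$
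By [St], their images in $L$ are regular and form a section of $L\to T/W^L$.

For $L=G$ we denote this lifted section by $a\mapsto\tilde\gamma_a$. It sends $\mathfrak c(F)$ into $G(F)\subset\tilde G$. For almost all $v$ it sends $\mathfrak c(\mathfrak o_v)$ to elements of $K_v\subset\tilde G_v$ with regular reduction. Every construction below applies to $\tilde L$ with its own section.

**Lemma 3.1.** *An element of the section of $\tilde L_v$ with image $a\in\mathfrak c^{\rm rs}$ is conjugate in $\tilde G_v$ to $\tilde\gamma_a$. In particular this holds for $\mathbf t(\gamma)$ with $\gamma\in T(F_v)$ regular.*

*Proof.* For each simple root $\alpha$ outside $L$, replace the factor $\tilde h_\alpha(a_j)$ by
$$\tilde h_\alpha(a_j)u_{-\alpha}(a_j)=u_\alpha(a_j)\tilde w_\alpha(-1)u_\alpha(a_j^{-1}).$$
The product changes by an element of the unipotent radical of the opposite parabolic. By regularity its conjugacy class is unchanged.

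It now lies in $U\tilde cU$, where $\tilde c$ is the point of the section of $\tilde G_v$ with all $x_j=0$ and the same remaining torus coordinates. Every element of this double coset is $U(F_v)$-conjugate to a point of the section [St, 8.9; HL]. This remains true in the cover, because unipotent lifts are compatible with conjugation. ∎

**The torsor $\mathcal K$.** By [De, Zh] the cover comes from a pointed morphism $BG\to B^4\mu_n^{\otimes2}$ of étale stacks. An automorphism $\gamma$ of a $G$-torsor therefore gives an étale 3-cocycle $\mathcal A(\gamma)$, that is, an object of $B^3\mu_n^{\otimes2}$. It is functorial, and additive in $\gamma$.

For finite $v$ one has $H^3(F_v,\mu_n^{\otimes2})=0$ and $H^2(F_v,\mu_n^{\otimes2})=\mu_n$. The fibre of $\tilde G_v$ over $\gamma$ is the set of classes of trivializations of $\mathcal A(\gamma)$. Trivializations over $F$ and $\mathfrak o_v$ give the splittings over $G(F)$ and $K_v$. We push coefficients along $\mu_n^{\otimes2}\to\mathbb Q/\mathbb Z(1)$.

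Let $\gamma$ lie in a torus $S\subset G$. It is an automorphism of every $S$-torsor, so $\mathcal A(\gamma)$ is an object on $BS$. The cohomology sheaves of $BS$ with coefficients in $\mathbb Q/\mathbb Z(1)$ vanish in degrees 1 and 3. In degree 2 the sheaf is
$$\hat S_{\rm tor}=X^*(S)\otimes\mathbb Q/\mathbb Z.$$
Consider the pointed isomorphisms from $\mathcal A(\gamma)$ to the constant object with the same fibre at the base point. They form an étale $\hat S_{\rm tor}$-torsor $\mathcal K(S,\gamma)$. Equivalently, this is the sheaf of trivializations modulo those coming from the base, so it is independent of the base point.

The construction works in families. The universal element of $T$ gives a $W$-equivariant torsor $\mathcal K_T\to T$, written $x\mapsto\gamma(x)$. Its regular part descends to $\mathcal K\to\mathfrak c^{\rm rs}$, with fibre $\mathcal K_a=\mathcal K(G_{\gamma_a},\gamma_a)$.

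Let $x\in\mathcal K_a(F_v)$ and $S=G_{\gamma_a}$. Each $\gamma\in G(F_v)$ over $a$ determines a point $\operatorname{inv}(\gamma_a,\gamma)$ of $BS$. Thus $x$ identifies the $\mathbb C^\times$-torsors generated by the fibres of the cover over $\gamma$ and over $\gamma_a$. Let
$$\Delta_x(\tilde\gamma)\in\mathbb C^\times$$
be the resulting ratio of $\tilde\gamma$ to $\tilde\gamma_a$. This function is genuine, locally constant and invariant under conjugation. For $\kappa\in\hat S_{\rm tor}^\Gamma$, where $\Gamma$ denotes the Galois group,
$$\Delta_{x\kappa}(\tilde\gamma)=\langle\kappa,\operatorname{inv}(\gamma_a,\gamma)\rangle\,\Delta_x(\tilde\gamma).\tag{3.1}$$
The pairing is the cup product, that is, the Tate–Nakayama pairing. Its sign convention will play no role.

A global point $x\in\mathcal K_a(F)$ spreads out, so $\Delta_x=1$ on $K_v$ for almost all $v$. Two trivializations over $F$ differ by a Brauer class. Hence
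$$\prod_v\Delta_{x,v}(\gamma)=1\qquad\text{for }\gamma\in G(F)\text{ over }a.\tag{3.2}$$

Define $b:T[n]\to\hat T[n]$ by $b(y(\zeta))=B_Q(y,\cdot)\otimes\zeta$.

**Lemma 3.2.** *There is a $W$-equivariant isomorphism*
$$\mathcal K_T=(T\times\hat T_{\rm tor})/\big((\delta u,\kappa)\sim(\delta,b(u)\kappa),\ u\in T[n]\big),\qquad\gamma(\delta,\kappa)=\delta^n.$$

*Proof.* The torsor comes from a $\hat T[n]$-torsor with a canonical $W$-invariant point over $1$. A pointed torsor of this kind has no automorphisms. It is the pushout of $n:T\to T$ along a homomorphism $T[n]\to\hat T[n]$.

Its class at $\gamma\in T(F_v)$ is the character by which $T(F_v)$ acts on the fibre of the cover over $\gamma$. By the commutator formula, the homomorphism is $b^{\pm1}$. We fix the sign in the identification of $\hat T_{\rm tor}$ so that it is $b$. ∎

**Endoscopic spaces.** The second coordinate maps $\mathcal K_T$ to the torsion subgroup of $\hat T/b(T[n])=\hat T^*$. Let $T_s$ be the fibre over $s$. The torus $T$ acts on it through the first coordinate, and $T_s$ is a torsor under $T/\ker b=T^*$. Here $T\to T^*$ is given by $y\mapsto ny$.

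Put $\Phi_s=\{\alpha:\alpha^{*\vee}(s)=1\}$. Let $W_s^0$ be its Weyl group, a normal subgroup of the stabilizer $W_s$. For $\alpha\in\Phi_s$ and $x=(\delta,\kappa)\in T_s$, choose $\zeta\in\mu_n$ with $\zeta^{Q(\alpha^\vee)}=\alpha^\vee(\kappa)$, and put
$$\boldsymbol\alpha(x)=(\zeta\,\alpha(\delta))^{n/n_\alpha}.$$
This is independent of the choices and equivariant under $W_s$.

Since $b(\alpha^\vee(\zeta))=\kappa/s_\alpha(\kappa)$, we have $s_\alpha x=(\delta\,\alpha^\vee(\zeta\alpha(\delta))^{-1},\kappa)$. In terms of $T^*$ this says
$$s_\alpha x=x\cdot\alpha^{*\vee}(\boldsymbol\alpha(x))^{-1}.\tag{3.3}$$
By (3.3) and equivariance, the functions $\boldsymbol\alpha$ satisfy the multiplicative relations of the roots $\alpha^*$.

Let $H$ be the group with torus $T^*$ and roots $\alpha^*$, $\alpha\in\Phi_s$. The $\boldsymbol\alpha$ define an equivariant map $T_s\to T_{H,\rm ad}$. Its fibre over $1$ is a $Z(H)$-torsor $\mathbf Z$. Given $\bar\rho:\Gamma\to W_s/W^0_s$, twist $H$ and $\mathbf Z$ by its lift preserving a chamber, and put
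$$\mathbf H(s,\bar\rho)=H\times^{Z(H)}\mathbf Z.$$
By (3.3), the semisimple classes of this linear space are parametrized by the $\bar\rho$-twist of $T_s/W_s^0$.

A rational point of $\mathcal K$ is a Galois-stable $W$-orbit of points $x\in\mathcal K_T$. A representative $x\in T_s$ gives a homomorphism $\rho_x:\Gamma\to W_s$. The $W_s^0$-orbits with $\rho_x$ lifting $\bar\rho$ are exactly the $G$-regular stable classes of $\mathbf H(s,\bar\rho)$. Indeed, the torus twisted by $\rho_x$ embeds in the quasi-split group $H$ [Ko1].

The elliptic endoscopic data of $G^*$ are the elliptic pairs $(s,\bar\rho)$ modulo $W$ and $Z$, and $s$ may be taken of finite order. We put
$$\mathbf H_z=\mathbf H(sz,\bar\rho)$$
for $z\in Z$ of finite order.

For $x\in\mathcal K_a(F_v)$, with $D$ the Weyl discriminant, define
$$O_v(x,f)=|D(\gamma_a)|_v^{1/2}\int_{(G/S)(F_v)}\Delta_x(\tilde\gamma)f(\tilde\gamma)\,d\gamma.$$
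We call $f^{\mathbf H}$ a *transfer* of $f$ if its normalized stable orbital integral at every $G$-regular $x$ is $O_v(x,f)$.

The torus $Z(\hat G)$ maps onto the identity component $Z^0$. By (3.1), $O_v(x,f)$ is invariant under its torsion points. So $\mathbf H_z$, together with its transfer, depends up to isomorphism only on the class of $z$ in $\pi_0(Z)$.

If $\rho_x$ takes values in $W^L$, Lemma 3.1 shows that $\Delta_x$ restricts to the factor for $\tilde L$. Hence transfer commutes with constant terms.

**Descent.** Let $\sigma\in G(F_v)$ be semisimple, with centralizer $C$, and let $S\subset C$ be a maximal torus. Let $u\in S(F_v)$ be such that $\sigma u^n$ is regular, and let $x$ be a rational point of $\mathcal K$ over it. Identify $S$ with $T$ over $\bar F_v$ and write $x=x_0u$, so that $\gamma(x_0)=\sigma$. Put
$$\Psi=\{\alpha\in\Phi_s:\boldsymbol\alpha(x_0)=1\}.$$
The $\alpha^*$ with $\alpha\in\Psi$ are the roots of the connected centralizer of $x_0$ in $H$. Note that $\tilde u^n$ does not depend on the lift $\tilde u$.

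**Lemma 3.3.** *The point $x_0$ determines a Galois-invariant element $\kappa_0$ of the torus dual to $S_{\rm sc}\subset C_{\rm sc}$. The roots of $C$ with $\alpha^\vee(\kappa_0)=1$ are those in $\Psi$. For $g\in(C_{\rm sc}/S_{\rm sc})(F_v)$ and $u_g=gug^{-1}$,*
$$\Delta_x(\tilde\sigma\tilde u_g^n)=\langle\kappa_0,\operatorname{inv}(g)\rangle\,\Delta_x(\tilde\sigma\tilde u^n).$$

*Proof.* Since $\mathcal A$ is additive and killed by $n$, there is an isomorphism $\mathcal A(\sigma)\simeq\mathcal A(\sigma u^n)$ on $BS$. On fibres of the cover it is multiplication by $\tilde u^n$. On $\mathcal K_T$ it is translation by $u$: both maps are algebraic in $u\in T$, and they agree at $u=1$. So we may compare the lifts of $\sigma$ by means of $x_0$.

The object $\mathcal A(\sigma)$ extends to $BC$. Its pullback to $BC_{\rm sc}$ is canonically constant, since $BC_{\rm sc}$ has no geometric cohomology in degrees 1, 2, 3. On $BS_{\rm sc}$, the point $x_0$ differs from this trivialization by an element $\kappa_0$. The canonical trivialization identifies $\tilde\sigma$ with itself along $C_{\rm sc}/S_{\rm sc}$, which proves the formula.

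Write $x_0=(\delta,\kappa)$. We claim that
$$\alpha^\vee(\kappa_0)=\alpha^\vee(\kappa)\,\alpha(\delta)^{Q(\alpha^\vee)}.\tag{3.4}$$
The left side can be computed on the root subgroup $SL_2$. As $\sigma$ varies in $\ker\alpha$, both sides are then trivializations of the pushout of $\mathcal K_T$ by $\alpha^\vee$, and they agree at $\sigma=1$. This proves (3.4) if $\ker\alpha$ is connected. That holds in $G'$, and (3.4) for $G$ follows by restriction.

The right side of (3.4) equals 1 exactly when $\alpha\in\Psi$. ∎

## 4. The elliptic terms

We use the following facts about Lie algebras over $p$-adic fields.

- The transfer factor is $\langle\kappa,\operatorname{inv}\rangle$, with the invariant taken relative to a Kostant section [Ko3]. The same formula gives a transfer factor on a pure inner form [Ka].
- Transfer exists, and the fundamental lemma holds for large $p$ [Ng, Wa1, Wa2].
- Suppose two quasi-split Lie algebras have the same Cartan space, with its Galois action, and proportional roots. Then they have the same normalized stable orbital integrals. For large $p$, in the unramified case, their units correspond. This is non-standard endoscopy [Wa3, §1.8; Ng].

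**Proposition 4.1.** *Every $f$ on $\tilde G_v$ has a transfer. At infinite places transfer preserves $K$-finiteness and commutes with multipliers.*

*Proof.* At a complex place, $O_v(x,f)$ is the Harish-Chandra transform of $f$ evaluated at $\gamma(x)$. The assertions follow from the Paley–Wiener theorem [CD].

Let $v$ be finite. The function $O_v(\cdot,f)$ has relatively compact support in the variety of classes of $\mathbf H$. It therefore suffices to work near one class $x_0$, lying over some $a_0\in\mathfrak c(F_v)$ [LS, §2].

The nearby regular classes are $x=x_0\exp(X_H/n)$. They are partitioned by the Galois action induced on $\Psi$. Fix one such action. Then $X_H$ runs through the small stable classes of the corresponding quasi-split Lie algebra. Put $\widetilde\exp X=\tilde u^n$, where $u=\exp(X/n)$.

Let $\gamma_{a_0}=\sigma_0u_0$ be the Jordan decomposition and let $C_0=G_{\sigma_0}$. The element $u_0$ is regular unipotent in $C_0$. For $a$ near $a_0$, an element near 1 conjugates $\gamma_a$ to $\sigma_0\exp X_a$, with $X_a$ on a Kostant section through $\log u_0$. By continuity, it conjugates $\tilde\gamma_a$ to $\tilde\sigma_0\,\widetilde\exp X_a$ for a fixed lift $\tilde\sigma_0$.

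Let $\sigma$ be any semisimple element over $a_0$. Its centralizer $C$ is the twist of $C_0$ by some $\xi\in H^1(F_v,C_0)$. We claim that
$$\Delta(X_H,X):=\Delta_x(\tilde\sigma\,\widetilde\exp X),\qquad X\in\operatorname{Lie}C,$$
is a transfer factor for the endoscopic datum defined by $\kappa_0$. For $\xi=1$ this is Lemma 3.3.

In general, let $C_2=C_{0,\rm sc}\rtimes C_0$, with the maps $p_1(g,c)=gc$ and $p_2(g,c)=c$ to $C_0$. The object $p_1^*\mathcal A(\sigma_0)-p_2^*\mathcal A(\sigma_0)$ is trivial on $BC_0$. This trivialization extends uniquely to $BC_2$, since the two stacks have the same cohomology sheaves in degrees at most 3.

Take two pairs $(X_H,X)$ and $(X'_H,X')$. Together they define a regular element in the Lie algebra of the $\xi$-twist of $C_2$. On its centralizer, $p_1^*x_0-p_2^*x_0$ differs from the trivialization just constructed by an element $\kappa_2$ of the dual torus. This element depends only on $x_0$ and lifts $(\kappa_0,\kappa_0^{-1})$. As in Lemma 3.3,
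$$\Delta(X_H,X)/\Delta(X_H',X')=\langle\kappa_2,\operatorname{inv}\rangle,$$
where the invariant is relative to the Kostant section.

This ratio is therefore a transfer factor for a pure inner form of $C_2$, whose derived group has simply connected cover $C_{\rm sc}\times C_{\rm sc}$. Fixing the second pair proves the claim.

By Harish-Chandra descent, $O_v(x,f)$ is now a finite sum, over the classes of $\sigma$, of endoscopic orbital integrals on $\operatorname{Lie}C$. Standard transfer makes it a stable orbital integral on the Lie algebra with roots $\Psi$. Non-standard transfer replaces the roots $\alpha$ by $\alpha^*$, which gives the Lie algebra of the centralizer of $x_0$ in $H$.

Our function depends only on $x$, so it is invariant under the component group of that centralizer. By descent for stable orbital integrals [MW, I.4.8], it is a stable orbital integral on $\mathbf H$ near $x_0$. ∎

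**Proposition 4.2.** *Outside a finite set of places depending only on $\tilde G$, the unit of $\tilde G_v$ transfers to the unit of $\mathbf H(s,\bar\rho)$ if $\bar\rho$ is unramified at $v$, and to zero otherwise.*

*Proof.* Both sides vanish unless $a\in\mathfrak c(\mathfrak o_v)$. In that case write the topological Jordan decomposition as $\gamma_a=\sigma u^n$, and use the notation of Lemma 3.3.

By [Ko2, 7.1], the integral over the stable class reduces to an integral over the elements $\sigma u_g^n$ with $u_g\in C(\mathfrak o_v)$. The splitting over $K_v$ sends such an element to $\tilde\sigma\tilde u_g^n$, with $\tilde\sigma$ fixed, and $\Delta_x(\tilde\sigma\tilde u^n)=1$. Moreover $\log u^n$ has regular reduction, so it is integrally conjugate to a point of a Kostant section.

By Lemma 3.3, $O_v(x,f)$ is thus the normalized $\kappa_0$-orbital integral of the unit of $\operatorname{Lie}C$. Let $\Gamma_v^0$ be the inertia group. If $\rho_x(\Gamma_v^0)\not\subset W(\Psi)$, the datum $\kappa_0$ is ramified and the integral vanishes, as in [Ko2, 7.5]. This always happens if $\bar\rho$ is ramified.

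Otherwise, the standard and non-standard fundamental lemmas identify the integral with the stable orbital integral of the unit on the unramified Lie algebra with roots $\alpha^*$, $\alpha\in\Psi$.

For unramified $\bar\rho$, apply the same descent on $\mathbf H$ [Wa3, §5]. The stable class $x$ meets $\mathbf H(\mathfrak o_v)$ exactly when $\rho_x(\Gamma_v^0)\subset W(\Psi)$. In that case it gives the same Lie algebra integral.

The torus measures agree, because $T^*\to T$ has degree prime to $p$. Only finitely many root data occur, so the excluded set of places is finite. ∎

**Proposition 4.3.** *One has*
$$J_{\rm ell}(f)=\sum_H\frac{\iota(G^*,H)}{|\pi_0(Z)|}\sum_{z\in\pi_0(Z)}S^{\mathbf H_z}_{\rm ell}(f^{\mathbf H_z}).$$

*Proof.* Fix an elliptic $a\in\mathfrak c^{\rm rs}(F)$, with torus $S$. We first show that $a$ contributes zero if $\mathcal K_a(F)=\emptyset$.

Embed $S$ in an induced torus $S_1$ and put $S_2=S_1/S$. As $F$ is totally imaginary, $H^3(F,X^*(S_2))=0$. So the class of $\mathcal K_a$ in $H^1(F,\hat S_{\rm tor})=H^2(F,X^*(S))$ lifts to some $\omega\in H^2(F,X^*(S_1))$. View $\omega$ as a Hecke character of finite order.

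On $BS=[S_2/S_1]$, the line bundle defined by $\mathcal A$ is then the constant bundle on $S_2$, with $S_1$ acting through $\omega$.

Let $y\in S_1(\mathbb A)$ have image in $S_2(F)$. It defines a locally trivial $S$-torsor with an adelic trivialization. By the Hasse principle for $G$, twisting by it permutes the pairs $(\gamma,g)$ modulo $G(F)$, where $\gamma\in G(F)$ lies over $a$ and $g\in G(\mathbb A)$. It preserves the measure and the element $g^{-1}\gamma g$, and it multiplies the lift of this element by $\omega(y)^{\pm1}$.

Hence the contribution vanishes unless all these $\omega(y)$ equal 1. In that case $\omega$ comes from a Hecke character of $S_2$ of finite order, so $\mathcal K_a$ is trivial.

Now suppose $x\in\mathcal K_a(F)$. Then $\Delta_xf$ is an ordinary function on the adelic stable class. By (3.2) it has the same orbital integrals as $f$ at rational points. Apply the usual pre-stabilization [Ko2, §9] to it. Here $\operatorname{Tam}(G)=1$, and the relevant group of characters is $\hat S^\Gamma/Z(\hat G)$. With (2.3) and (3.1) we get
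$$J_{\rm ell}(f)=\frac1{\operatorname{cov}(G)}\sum_{x\in\mathcal K(F)_{\rm ell}/Z(\hat G)_{\rm tor}}\ell(S)\prod_vO_v(x,f_v).$$

The isogeny $Z(\hat G)\to Z^0$ has degree $\operatorname{cov}(G^*)/\operatorname{cov}(G)$. Sorting the points by $(s,\bar\rho)$ gives
$$J_{\rm ell}(f)=\sum_{s\bmod Z^0}\ \sum_{\bar\rho}\frac{|W_s^0|}{|W|}\operatorname{Tam}(H)^{-1}S_{\rm ell}^{\mathbf H(s,\bar\rho)}(f^{\mathbf H(s,\bar\rho)}),$$
where only elliptic pairs occur.

The $W$-orbit of $(sZ,\bar\rho)$ has $|W|/(|W_s^0|\,|\mathrm{Out}(H)|)$ elements, where $\mathrm{Out}(H)$ is the outer automorphism group of the datum. The proposition follows, since
$$\iota(G^*,H)=|\pi_0(Z)|\operatorname{Tam}(H)^{-1}|\mathrm{Out}(H)|^{-1}.\qquad∎$$

From now on, the endoscopic spaces of a cover are the $\mathbf H_z$, with the coefficients of Proposition 4.3. With this convention (2.2) holds for all spaces, and Theorem 1.1 asserts (2.5) for covers.

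## 5. The auxiliary place

In this section $v$ is a finite place outside the exceptional set, at which the space $\mathbf X$ is split. Let $\varpi$ be a uniformizer, $q$ the residue cardinality and $I$ the standard Iwahori subgroup.

For a cover, "roots" and "coroots" now mean the $\alpha^*$ and $\alpha^{*\vee}$. We use the theory of unramified genuine principal series in [McN, Gao, GGK].

For a linear space, we identify $\mathbf X(F_v)$ with $X(F_v)$ by an integral point of its Cartan subspace. The corresponding automorphism lies in $T_{\rm ad}(\mathfrak o_v)$. It acts trivially on the $I$-fixed vectors of unramified principal series, so the twisting has no effect below.

**Regular functions.** Let $\mu\in\Lambda$ be regular and dominant for $X$. Let $\theta_\mu$ be the $I$-biinvariant function supported on $I\mu(\varpi)I$ with value $\delta_B^{1/2}(\mu(\varpi))/\operatorname{vol}(I)$ at $\mu(\varpi)$. On a cover we take this value at $\mathbf t(\mu(\varpi))$.

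One has $\theta_\mu*\theta_{\mu'}=\theta_{\mu+\mu'}$. These operators act on $\tau^I$ as the torus acts on the $T(\mathfrak o_v)$-invariants of the normalized Jacquet module. Their joint eigenvalues, counted with multiplicity, are characters $\chi$ of $\Lambda$. We call them the *exponents* of $\tau$.

Let $\Lambda^+$ be the set of elements of $\Lambda$ that are regular and dominant for $G$. For $\phi=\sum\phi(\mu)e^\mu\in\mathbb C[\Lambda^+]$, extend $\mu\mapsto\phi(\mu)$ to a $W$-invariant function on $\Lambda$, and put
$$\Theta_\phi=\sum_{\mu\text{ dominant for }X}\phi(\mu)\theta_\mu.$$

**Lemma 5.1.** *The functions $\Theta_\phi$ on the various spaces correspond under transfer. They transfer to zero on endoscopic spaces that are not split at $v$.*

*Proof.* As in [Fl2, La], conjugation gives a bijection
$$I/T(\mathfrak o_v)\times\mu(\varpi)T(\mathfrak o_v)\to I\mu(\varpi)I.$$
So $\Theta_\phi$ is supported on split regular elements. Its normalized orbital integral at an element of valuation $\mu$ is $\phi(\mu)$.

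On a cover, this is the orbital integral at $\mathbf t(\gamma(x))$, by (2.1). The factor $\Delta_x$ equals 1 there, by Lemma 3.1. On linear spaces the transfer factor on the split torus is also 1. ∎

**The unit.** Put $\xi_\chi=\log|\chi|$, a linear form on $\Lambda$. Let $W^X$ be the absolute Weyl group of $X$. Define
$$a_X(\chi)=\begin{cases}|\operatorname{Stab}_{W^X}(\xi_\chi)|^{-1}&\xi_\chi\text{ is dominant for }X,\\0&\text{otherwise.}\end{cases}$$
For $y$ in the coweight lattice, let $K_y$ be the conjugate of $K_v$ by $y(\varpi)\in T_{\rm ad}(F_v)$. On a cover, $y$ runs over $\bigoplus\mathbb Z\,n_\alpha\varpi_\alpha^\vee$, where the $\varpi_\alpha^\vee$ are the fundamental coweights of $G$. It acts through $G'$, and it centralizes $\tilde T_v$ by the definition of the form on $G'$.

**Lemma 5.2.** *For irreducible $\tau$, the mean of $\dim\tau^{K_y}$ over $y$ equals the sum of $a_X(\chi)$ over the exponents of $\tau$.*

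*Proof.* Consider an unramified principal series whose parameter $\chi$ has $\xi=\xi_\chi$ dominant. Let $M$ be the Levi subgroup centralizing $\xi$. The principal series $\mathcal I^M(\chi)$ is unitary up to a twist.

By Harish-Chandra's commuting algebra theorem ([Li2] for covers), its commutant is spanned by the normalized operators $R_w$ with $w\chi=\chi$. Conjugation by $y(\varpi)$ multiplies $R_w$ by $\chi(y-wy)^{\pm1}$.

Suppose all these numbers equal 1. Then $w$ fixes a lift of $\chi$ to the simply connected dual group. By Steinberg's theorem, $w$ is a product of reflections with $\chi(\alpha^\vee)=1$. The Plancherel factors of these roots vanish, so $R_w$ is scalar.

Thus $\mathcal I^M(\chi)$ is irreducible under $M$ and the $y(\varpi)$ together. Its constituents, say $m$ in number, are permuted transitively by the $y(\varpi)$.

By the Langlands classification ([BJ] for covers), each constituent induces to a representation with a unique irreducible subrepresentation. These $m$ subrepresentations are again permuted transitively. Each has exactly $|W^M|/m$ dominant exponents, so its sum of the $a_X(\chi)$ is $1/m$.

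By the Gindikin–Karpelevich formula, exactly one of them is $K_v$-spherical. So for each of them the mean of $\dim\tau^{K_y}$ is also $1/m$.

Every irreducible $\tau$ with a dominant exponent arises in this way, and so does every $K_y$-spherical one. For other $\tau$ both sides vanish. ∎

**Weighted characters.** Let $L$ be a Levi subspace of $\mathbf X$ defined over $F$. Let $g(\mu,\chi)$ be a $W^L$-invariant function, supported on finitely many regular $\mu$. Put
$$\tau\langle g\rangle=\sum_{\mu\text{ dominant for }L}\ \sum_{\chi\text{ exponent of }\tau}g(\mu,\chi).$$
Extend this notation to any distribution $D$ for which $\mu\mapsto D(\theta_\mu)$ is a finite combination of characters of $\Lambda$. Characters are linearly independent on a cone. So Lemma 5.1, applied to $L$, gives
$$D(f)=\sum_ic_iD_i(f^{L_i})\ \text{ for all }f\quad\Longrightarrow\quad D\langle g\rangle=\sum_ic_iD_i\langle g\rangle\tag{5.1}$$
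for endoscopic spaces $L_i$ of $L$.

Let $\tau$ be irreducible and unitary on $L(F_v)$, with Iwahori-fixed vectors. Divide the intertwining integrals $J_{P'|P}(\tau_\lambda)$ by the product, over the roots separating $P$ from $P'$, of the Gindikin–Karpelevich factors
$$c_\alpha(\chi)=\frac{1-q^{-1}\chi(\alpha^\vee)}{1-\chi(\alpha^\vee)}.$$
This product is the same for all exponents $\chi$ of $\tau_\lambda$.

The resulting operators $R_{P'|P}$ are transitive. They are unitary for imaginary $\lambda$, since $\bar\chi^{-1}\in W^L\chi$. Being rational, they are therefore regular there. Let
$$\mathcal R_{P'}(\lambda,\lambda')=R_{P'|P}(\lambda)^{-1}R_{P'|P}(\lambda+\lambda')$$
be the associated family in $\lambda'$, with limit $\mathcal R_L(\tau_\lambda)$.

**Lemma 5.3.** *There is a rational function $d$ of one variable, depending only on $q$, such that for generic $\lambda$*
$$\operatorname{tr}\big(\mathcal R_L(\tau_\lambda)\mathcal I(\tau_\lambda,\Theta_\phi)\big)=\tau_\lambda\langle\phi\,g_L^X\rangle,\qquad g_L^X(\mu,\chi)=\sum_\Xi\operatorname{vol}(\Xi)\prod_{\alpha\in\Xi}d(\chi(\alpha^\vee)).$$
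*Here $\Xi$ runs over the sets of roots of $X$, positive on $\mu$, whose coroots project to a basis of $\mathfrak a_L^X$. The number $\operatorname{vol}(\Xi)$ is the covolume of that basis.*

*Proof.* Let $B'$ run over the Borel subgroups containing the torus that meet $L$ in its fixed Borel subgroup. Integration over the Bruhat cells, as in the construction of Casselman's basis, gives for generic $\lambda$ an isomorphism
$$E_P(\lambda):\mathcal I_P(\tau_\lambda)^I\to\bigoplus_{B'}\tau^{I\cap L}.$$
It has three properties.

1. In the compact picture it is triangular for the Bruhat order, with diagonal blocks independent of $\lambda$.
2. It carries $\theta_\mu$ to the operator acting on the summand $B'$ by $\tau_\lambda(\theta_{\mu'})$, where $\mu'$ is the conjugate of $\mu$ in the chamber of $B'$.
3. The operator $E_{P'}R_{P'|P}E_P^{-1}$ is block diagonal. Its block at $B'$ is $e_{P'}/e_P$, where $e_P$ is the product of the $c_{-\alpha}$ over the roots of $B'$ that are not roots of $P$. These factors are evaluated on the torus action on $\tau_\lambda^{I\cap L}$.

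For (3), the composite of two intertwining integrals acquires a factor $c_\alpha c_{-\alpha}$ for each wall crossed twice. Dividing by the normalizing factor gives the formula for generic principal series. It extends by analytic continuation, and then passes to the subrepresentation $\tau$.

Now substitute (3) into $\mathcal R_{P'}$. The factor $E_P(\lambda+\lambda')$ is common to all $P'$. In the limit defining $\mathcal R_L$ it may be replaced by $E_P(\lambda)$.

By (1), the factor $E_{P'}(\lambda)E_{P'}(\lambda+\lambda')^{-1}$ is unitriangular. All the remaining operators are block diagonal, so it does not affect the trace.

For each $B'$ and each exponent $\chi$ of $\tau_\lambda$, we are left with the scalar family $e_{P'}(\chi_{\lambda'})/e_{P'}(\chi)$, up to a common factor tending to 1. This family is a product over roots. The formula of [Ar1, II, §7] gives the assertion, with $d$ obtained from the logarithmic derivative of $c_{-\alpha}$. ∎

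## 6. Asymptotic study of the spectral side

Consider finitely many spaces $\mathbf X_i$, with test functions $f_i$ equal to the unit outside a large finite set $V$. We assume that all the spaces are unramified outside $V$.

**Choice of the place.** Let $E/F$ be a Galois extension splitting all the $\mathbf X_i$. Choose $v\notin V$ that splits completely in the ray class field of $E$ of a sufficiently deep modulus supported on $V$. A prime of $E$ above $v$ then has a generator $\varpi_E$ which is a highly divisible power at all places above $V$.

For a coweight $y$, the rational point $N_{E/F}(y(\varpi_E))$ of the adjoint torus acts on $\mathbf X_i$ and preserves $J_{\mathrm{disc},\nu}$. It acts by inner automorphisms at $V$, preserves the units outside $V\cup\{v\}$, and carries $K_v$ to $K_y$.

So in $J_{\mathrm{disc},\nu}(f_i)$ we may average over the $K_y$ and apply Lemma 5.2. Write
$$J_{\mathrm{disc},\nu}(f_i^v\otimes\Theta_{e^\mu})=\sum_\chi m_{i,\nu}(\chi)\,\chi(\mu),\qquad\mu\in\Lambda^+.$$
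Then
$$J_{\mathrm{disc},\nu}(f_i)=\sum_\chi a_G(\chi)\,m_{i,\nu}(\chi).\tag{6.1}$$
To pass from $a_X$ to $a_G$ we used the following count. An $X$-dominant $\xi$ lies in the closures of exactly $|W_\xi|/|W^X_\xi|$ of the chambers of $W$ contained in the dominant chamber of $X$.

For a multiplier $\beta$, put $f[\beta,\phi]=f^v_\beta\otimes\Theta_\phi$. The part of (2.4) that is weighted entirely at $v$ is
$$J_t^\flat(f[\beta,\phi])=\sum_{L\ne X}\frac{|W_0^L|}{|W_0^X|}\sum_{\tau}a^L_{\rm disc}(\tau)\int\operatorname{tr}\mathcal I(\tau^v_\lambda,f^v_\beta)\cdot\tau_{v,\lambda}\langle\phi\,g_L^X\rangle\,d\lambda.\tag{6.2}$$

**A bound for large $t$.**

**Lemma 6.1.** *Suppose that $f[\beta,\phi]$ is supported in $\log\|x\|\le N$, modulo $A_{X,\infty}$. Let $M$ bound $|\hat\beta(\nu)|\,\|\Theta_\phi\|_1$ on the unitary representations that have $\|\operatorname{Im}\nu\|>t_0$ and contain a $K$-type of $f^v$. Then*
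$$\sum_{t>t_0}|J_t(f[\beta,\phi])|\le C(1+N)^eM,$$
*where $C$ and $e$ do not depend on $\beta$, $\phi$ or $t_0$.*

*Proof.* For linear spaces this follows from the absolute convergence of the spectral side in trace norm [FLM, MüW].

For covers, let $\Omega^T$ be the positive operator given by the inner products of truncated Eisenstein series. Suppose all simple roots exceed $C_0(1+N)$ on the truncation parameter $T$. Then $J_t^T(h)$ is a sum of integrals of $\operatorname{tr}(\Omega^T\mathcal I(\lambda,h))$ against positive measures, for every $h$ with this support bound [Li3, Prop. 4.2]. The constant $C_0$ is independent of the cuspidal datum, as in [Ar1, I, Appendix].

By the Dixmier–Malliavin theorem, $f^v$ is a finite sum of convolutions $h_1*h_2$. Extend each $h_j$ by the idempotent of $I$ at $v$. On the relevant representations, the corresponding summand of $\mathcal I(\lambda,f[\beta,\phi])$ has the form $\mathcal I(h_1)\,A\,\mathcal I(h_2)$ with $\|A\|\le M$.

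By Cauchy–Schwarz, its contribution to $\sum_{t>t_0}|J_t^T|$ is at most
$$M\,J^T(h_1*h_1^*)^{1/2}J^T(h_2^**h_2)^{1/2}.$$
The two distributions on the right are fixed polynomials in $T$. Each $J_t^T$ is a polynomial of bounded degree. We recover $J_t=J_t^{T_0}$ by interpolation from the points $T_0+j(1+N)T_1$, $j=1,2,\dots$, with $T_1$ fixed and sufficiently regular. ∎

**Extraction of the discrete part.**

**Proposition 6.2.** *Let $c_i\in\mathbb C$. Suppose that for all $\beta$, $\phi$ and $t$,*
$$\sum_ic_iJ_{\rm ell}(f_i[\beta,\phi])=0,\qquad\sum_ic_iJ_t^\flat(f_i[\beta,\phi])=0.$$
*Then $\sum_ic_iJ_{\mathrm{disc},\nu}(f_i)=0$ for every $\nu$.*

*Proof.* Fix $\nu$, and fix $\chi_0$ such that $\xi_0=\log|\chi_0|$ is dominant for $G$. By (6.1) it suffices to show that
$$m:=\sum_ic_i\,m_{i,\nu}(\chi_0)$$
vanishes. We may assume that $\nu$ is the infinitesimal character of a unitary representation.

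*Step 1: the direction.* Choose $\mu\in\Lambda^+$ with two properties.

(a) For every proper parabolic of every $X_i$, the determinant of the adjoint action on its unipotent radical pairs nontrivially with every $w\mu$, $w\in W$.

(b) For every orthogonal projection $\mathrm{pr}$ onto a subspace spanned by roots, $\langle\mathrm{pr}\,\xi_0,\mu\rangle\le\langle\xi_0,\mu\rangle$.

At $\mu=\xi_0$ the difference in (b) is $\|\xi_0-\mathrm{pr}\,\xi_0\|^2$. If this is zero, the difference vanishes for all $\mu$. So any generic direction close enough to $\xi_0$ will do.

Put $\varrho=|\chi_0(\mu)|$. Choose $A$ with $\|\theta_{w\mu}\|_1\le A$ on all the spaces.

*Step 2: the multiplier.* Let $\beta_0$ be a smooth radial probability density on $\mathfrak h$, supported in the ball of radius $\epsilon/4$. Its transform is a real power series in the Casimir eigenvalue, so it is real on unitary representations.

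Put $p=\hat\beta_0^2/\hat\beta_0(\nu)^2$. The real parts of the relevant infinitesimal characters are bounded. So for small $\epsilon$ we have $0\le p\le2$ on them.

Define $\beta$ by $\hat\beta=p(2-p)$. Its support has radius at most $\epsilon$. On the relevant infinitesimal characters,
$$0\le\hat\beta\le1=\hat\beta(\nu),$$
and $\hat\beta$ tends to zero at infinity. We take $\epsilon$ small compared with the nonzero pairings in (a). Then we choose $t_0>\|\operatorname{Im}\nu\|$ such that
$$\hat\beta(\nu')\le\varrho/(2A)\qquad\text{for }\|\operatorname{Im}\nu'\|\ge t_0.\tag{6.3}$$

*Step 3: the test functions.* Only finitely many pairs $(L,\tau)$ occur in (2.4) with $t\le t_0$. As $\lambda$ varies over complex values, the exponents of $\tau_{v,\lambda}$ and their $W$-translates describe finitely many cosets of subtori in $\operatorname{Hom}(\Lambda,\mathbb C^\times)$. For $L=X_i$ these cosets are points.

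Choose $r_1\in\mathbb C[\Lambda^+]$ that equals 1 at $\chi_0$ and vanishes on each coset not containing $\chi_0$. Put $r=r_1^{|W|}$.

Choose a multiplier $\eta$ supported at 0 such that $\hat\eta(\nu)=1$, and such that $\hat\eta$ vanishes at the other infinitesimal characters of the discrete terms with $t\le t_0$. Set
$$f_{i,k}=f_i[\eta*\beta^{*k},\ re^{k\mu}].$$
By construction,
$$\sum_ic_i\sum_{t\le t_0}J_{\mathrm{disc},t}(f_{i,k})=m\,\chi_0(\mu)^k.\tag{6.4}$$

Suppose a coset contains $\chi_0$. The central character of $\tau_v$ is unitary, so the real parts of its exponents are orthogonal to $\mathfrak a_L$. For imaginary $\lambda$, the real part on this coset is therefore a projection $\mathrm{pr}\,\xi_0$.

By (b), the eigenvalues of $\theta_{w\mu}$ on the image of the corresponding operator $r$ have modulus at most $\varrho$. The spaces of $I$-fixed vectors have dimension at most $|W|$. Triangularizing, we get
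$$\|\mathcal I(\tau_{v,\lambda},\Theta_{re^{k\mu}})\|\le Ck^{|W|}\varrho^k\tag{6.5}$$
for all these $\tau$, uniformly for imaginary $\lambda$.

*Step 4: the geometric side.* Suppose a rational element $\gamma$ of a proper Levi subspace contributes to the kernel attached to a parabolic with unipotent radical $N$. Consider the element $\det(\operatorname{Ad}\gamma\,|\operatorname{Lie}N)$ of $F^\times$.

By (a), the logarithm of its absolute value at $v$ has size at least $ck-O(1)$, with $c>0$ independent of $\epsilon$. The other finite places contribute $O(1)$. The infinite places contribute $O(\epsilon k)+O(1)$. For large $k$ this contradicts the product formula.

So the kernels of all proper parabolics vanish on the diagonal. By the same argument and the support condition at $v$, only strongly regular elliptic elements occur in the main kernel. Thus, for large $k$,
$$\sum_ic_iJ(f_{i,k})=\sum_ic_iJ_{\rm ell}(f_{i,k})=0.\tag{6.6}$$

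*Step 5: the continuous terms.* By Lemma 6.1 and (6.3), the terms with $t>t_0$ contribute $o(\varrho^k)$. We claim that for $t\le t_0$,
$$J_t(f_{i,k})=J_{\mathrm{disc},t}(f_{i,k})+J_t^\flat(f_{i,k})+o(\varrho^k).\tag{6.7}$$

Fix $L\ne X_i$ and $\tau$. By (6.3) and convergence in trace norm, we may insert a fixed smooth compactly supported cutoff in $\lambda$ into both (2.4) and (6.2).

Factor the global intertwining operators as the $R_{P'|P}$ at $v$ times operators away from $v$. Both factors are regular and invertible for imaginary $\lambda$. Taking traces gives a product of two scalar families: $u_{P'}$ at $v$, and $u^v_{P'}$ formed with $f^v_{i,\eta}$. By Arthur's product formula the integrand is
$$\hat\beta(\nu_\tau+\lambda)^k\sum_{P\in\mathcal F(L)}u_L^P(\lambda)\,(u^v)'_P(\lambda).$$
The term $P=X_i$ is the integrand of (6.2).

Let $P$ be proper. The factor $(u^v)'_P$ is smooth and independent of $k$. We integrate first over $\lambda''\in i(\mathfrak a_P^{X_i})^*$.

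The factor $u_L^P$ is a weighted character, on the Levi component of $P$, of the constant term of $\Theta_{re^{k\mu}}$. Its weight does not depend on $\lambda''$. So, as a function of $\lambda''$, it is a trigonometric polynomial. Its frequencies are the projections of $k(\log q)w\mu$, up to sign and a bounded error.

By (a), these frequencies have size at least $c'k$. The Fourier spectrum of $\hat\beta^k$ has radius $O(\epsilon k)$. Hence $\hat\beta^ku_L^P$ has its Fourier spectrum at distance at least $c'k/2$ from the origin. By (6.5) it is bounded by $Ck^{|W|}\varrho^k$.

Its integral against a fixed smooth compactly supported function is therefore $O(k^{-j}\varrho^k)$ for every $j$. This is uniform in the remaining variables, and it proves (6.7).

Finally, combine (6.4), (6.6) and (6.7) with the hypothesis on $J^\flat_t$. We obtain $m\,\chi_0(\mu)^k=o(\varrho^k)$, so $m=0$. ∎

## 7. Stabilization

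**The terms weighted at $v$.** Let $L'$ be a Levi subspace of a linear space $\mathbf H$. For $\Xi$ as in Lemma 5.3, let $Z_\Xi(L')$ be the common kernel of the coroots of $\Xi$ in $Z(\hat L')^\Gamma$. Put
$$s_{L'}^H(\mu,\chi)=\sum_\Xi\frac{\operatorname{vol}(\Xi)}{[Z_\Xi(L'):Z(\hat H)^\Gamma]}\prod_{\alpha\in\Xi}d(\chi(\alpha^\vee)).$$

The integrand of (6.2) is obtained from $J^L_{\mathrm{disc},t}$ by twisting by $\lambda$, evaluating on the constant term of $f^v_\beta$ away from $v$, and applying $\langle\phi\,g_L^X\rangle$ at $v$. Define $S_t^{\flat,\mathbf H}$ in the same way, with $S^{L'}_{\mathrm{disc},t}$ and $s^H_{L'}$ in their place. The exponents of $S^{L'}_{\mathrm{disc},t}$ are defined, by (2.5) and induction.

These integrands may have poles. We therefore insert throughout a $W$-invariant family of cutoffs, one on each $i\mathfrak a_L^*$, vanishing near the poles. The identities that we finally use involve only the $J_t^\flat$, and there the cutoffs can be removed by dominated convergence.

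**Lemma 7.1.** *Assume that $S_{\rm disc}$ is stable on the endoscopic spaces of the proper Levi subspaces of $\mathbf X$, and that (2.5) holds for those Levi subspaces. Then*
$$J_t^{\flat,\mathbf X}(f[\beta,\phi])=\sum_H\iota(X,H)\,S_t^{\flat,\mathbf H}(f^{\mathbf H}[\beta,\phi]).$$

*Proof.* First let $\mathbf X$ be linear. By [Ar4, I, Lemma 10.2], the sum over pairs $(H,L')$ on the right can be rearranged as
$$\sum_L\frac{|W_0^L|}{|W_0^X|}\sum_{L'}\iota(L,L')\sum_{s\in s'Z(\hat L)^\Gamma/Z(\hat X)^\Gamma}\frac{[Z(\hat L')^\Gamma:Z(\hat L)^\Gamma]}{[Z(\hat H(s))^\Gamma:Z(\hat X)^\Gamma]}\,(\cdots).$$
Here $L'$ is an elliptic endoscopic datum of $L$, with semisimple element $s'$, and only elliptic $H(s)$ occur. Since transfer commutes with constant terms, the summand depends on $s$ only through $s^{H(s)}_{L'}$.

Fix a set $\Xi$ occurring in $g_L^X$. It occurs in $s^{H(s)}_{L'}$ exactly when its coroots are trivial on $s$, and then $H(s)$ is elliptic. These coroots map $Z(\hat L)^\Gamma$ onto $(\mathbb C^\times)^\Xi$. So there are $[Z_\Xi(L):Z(\hat X)^\Gamma]$ such $s$.

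For each of them, the term $\operatorname{vol}(\Xi)\prod d(\chi(\alpha^\vee))$ has coefficient
$$[Z(\hat L')^\Gamma:Z(\hat L)^\Gamma]\,\big/\,[Z_\Xi(L'):Z(\hat X)^\Gamma].$$
Its total coefficient is therefore
$$[Z(\hat L')^\Gamma:Z(\hat L)^\Gamma]\,\big/\,[Z_\Xi(L'):Z_\Xi(L)]=1,$$
by the same surjectivity.

Thus the sum over $s$ replaces $s_{L'}^{H(s)}$ by $g_L^X$. By (2.5) for $L$ and by (5.1), the sum over $L'$ now gives the integrand of (6.2).

For $\mathbf X=\tilde G$, use the same rearrangement for $G^*$, with each summand averaged over $z\in\pi_0(Z)$. The Levi subspace of $\mathbf H(sz,\bar\rho)$ with group $L'$ is the endoscopic space of $\tilde L$ attached to $(sz,\bar\rho)$.

The map $\pi_0(Z)\to\pi_0(Z(\hat L^*))$ is surjective. So this average is the one that occurs in (2.5) for $\tilde L$, and it is independent of $s\in s'Z(\hat L^*)$. The rest of the proof is unchanged. The same argument applies to the covers of Levi subgroups. ∎

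**Proof of Theorem 1.1.** We prove together that $S_{\rm disc}$ is stable for linear spaces and that (2.5) holds for covers. We use descending induction on $\dim\mathfrak a_X$. For a fixed value of this dimension, we treat the linear spaces first, by induction on the number of roots. The hypotheses of Lemma 7.1 are then available.

Fix a test function and a sufficiently large $V$. Only finitely many iterated endoscopic spaces are unramified outside $V$. Choose $v$ as in §6 for all of them. By the fundamental lemmas and Lemma 5.1, no other endoscopic space contributes, whether the component at $v$ is the unit or $\Theta_\phi$.

Let $\mathbf H$ be linear, with test function $h$. The equations (2.2), (2.5) and Lemma 7.1 are triangular systems with the same coefficients. Solving them gives finitely many triples $(\mathbf X_i,c_i,f_i)$ such that
$$\begin{aligned}
S_{\rm ell}^{\mathbf H}(h[\beta,\phi])&=\sum_ic_iJ_{\rm ell}(f_i[\beta,\phi]),\\
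S_t^{\flat,\mathbf H}(h[\beta,\phi])&=\sum_ic_iJ_t^\flat(f_i[\beta,\phi]),\\
S^{\mathbf H}_{\mathrm{disc},\nu}(h)&=\sum_ic_iJ_{\mathrm{disc},\nu}(f_i).
\end{aligned}\tag{7.1}$$

Suppose the stable orbital integrals of $h_V$ vanish. Then the first line is zero. The second is zero by stability on proper Levi subspaces. By Proposition 6.2 the third is zero, so $S^{\mathbf H}_{\rm disc}$ is stable.

Now let $f$ be a test function on a cover. Form the difference between the cover and the weighted sum of its endoscopic spaces, and expand each of those by (7.1). This gives a finite linear combination of spaces with test functions.

Its elliptic terms vanish by Proposition 4.3, and its terms $J_t^\flat$ vanish by Lemma 7.1. By Proposition 6.2 its discrete part vanishes. This is (2.5) for the cover, and for $\tilde G$ it is the theorem. ∎
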